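\documentclass[11pt]{article}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\mathrm e}
\newcommand{\bx}{\mathbin{\square}}

\title{A nonlinear critical-sum inequality and the feasibility of quantile shares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Families $\A_1,\ldots,\A_r\subseteq2^{[n]}$ are cross-dependent if one cannot
choose pairwise disjoint sets $A_i\in\A_i$. We prove that such families satisfy
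$$
\sum_{i=1}^r\psi\bigl(1-\mu_{1/r}(\A_i)\bigr)\geq r,
\qquad\text{where}\quad
\psi(z)=\frac53\sqrt z+\frac{z}{1-z}.
$$
In particular, any $r$ families of $(1/r)$-biased measure at least $4/5$ have
pairwise disjoint representatives. For unequal biases with sum at most $1$, we
show that measure $99/100$ suffices.

Our main application answers a question of Babichenko, Feldman, Holzman and
Narayan on the fair division of indivisible goods: the $1/5$-quantile share is
feasible for any number of agents with arbitrary monotone valuations. They had
obtained the constant $1/(2\e)$ assuming the rainbow Erd\H{o}s matching
conjecture, and shown that no constant above $1/\e$ is possible. Our allocation
can be found in randomized polynomial time. We also prove that the
$1/100$-quantile share is feasible for agents with arbitrary entitlements.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
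Primary 05D05; Secondary 05D15, 60E15, 91B32.

\medskip
\noindent\textbf{Keywords.}
Rainbow matchings; biased measure; two-point inequality; disjoint occurrence;
fair division; quantile shares.
\end{abstract}

\section{Introduction}

Matching problems in extremal set theory ask how large a collection of families
must be before it has pairwise disjoint representatives. Write
$[n]=\{1,\ldots,n\}$. Families $\A_1,\ldots,\A_r\subseteq2^{[n]}$ are
\emph{cross-dependent} if there are no pairwise disjoint sets
$A_1\in\A_1,\ldots,A_r\in\A_r$. Let $\mu_p$ be the law of the random subset of
$[n]$ that contains each element independently with probability $p$. We call
$$
z_p(\A)=1-\mu_p(\A)
$$
the \emph{deficit} of $\A$ at bias $p$.

Suppose that $p_1+\cdots+p_r=1$, and send each element independently to part $i$
with probability $p_i$. The $i$-th part has law $\mu_{p_i}$. If the families are
cross-dependent, then some part lies outside its family, and so
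\begin{equation}\label{eq:linear}
\sum_{i=1}^r z_{p_i}(\A_i)\geq1.
\end{equation}
This is the critical-sum coupling that Chang, Liu and Liu~\cite{CLL} combined
with a sharp comparison between levels to prove the Frankl--Tokushige product
conjectures. For cross-intersecting families the resulting linear inequality is
attained by a star. For cross-dependent families, \eqref{eq:linear} only yields
a deficit of at least $1/r$, while the natural example has a much larger one.
Indeed, $r$ copies of
\begin{equation}\label{eq:cover}
\C_r=\{A\subseteq[n]:A\cap[r-1]\neq\varnothing\}
\end{equation}
are cross-dependent, and $z_{1/r}(\C_r)=(1-1/r)^{r-1}$, which decreases to
$1/\e$.

Our first result is a nonlinear counterpart of~\eqref{eq:linear} that does not
weaken as $r$ grows. Define an increasing function $\psi:[0,1]\to[0,\infty]$ by
\begin{equation}\label{eq:psi}
\psi(z)=\frac53\sqrt z+\frac{z}{1-z}\quad(0\leq z<1),
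\qquad \psi(1)=\infty.
\end{equation}

\begin{theorem}\label{thm:main}
Let $r\geq2$, and let $\A_1,\ldots,\A_r\subseteq2^{[n]}$ be cross-dependent. Then
\begin{equation}\label{eq:main}
\sum_{i=1}^r\psi\bigl(z_{1/r}(\A_i)\bigr)\geq r.
\end{equation}
In particular, $\mu_{1/r}(\A_i)<4/5$ for some $i\in[r]$.
\end{theorem}

The last assertion holds because $\psi(1/5)=\sqrt5/3+1/4<1$. The bias $1/r$ is
the largest for which such a statement can be true. The family
$\{A:|A|>n/r\}$ has no $r$ pairwise disjoint members, and its $\mu_p$-measure
tends to $1$ as $n\to\infty$ for every $p>1/r$. By~\eqref{eq:cover}, the
constant $4/5$ cannot be lowered below $1-1/\e$.

The comparison theorem of~\cite{CLL} carries Theorem~\ref{thm:main} to smaller
biases and to uniform families. For $\F\subseteq\binom{[n]}k$, put
$d(\F)=|\F|/\binom nk$.

\begin{corollary}\label{cor:levels}
Let $r\geq2$.
\begin{enumerate}[label={\rm(\roman*)}]
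\item If $0<p\leq1/r$ and $\A_1,\ldots,\A_r\subseteq2^{[n]}$ are
cross-dependent, then $\min_i\mu_p(\A_i)<1-5^{-rp}$.
\item Fix $\gamma>1$. If $n\geq\gamma rk$ and
$\F_1,\ldots,\F_r\subseteq\binom{[n]}k$ are cross-dependent, then
$$
\min_i d(\F_i)\leq1-5^{-1/\gamma}+o(1)
$$
as $k\to\infty$, uniformly in $n$ and $r$.
\end{enumerate}
\end{corollary}

We also treat unequal biases. For increasing families $\A_1,\ldots,\A_r$, let
$\A_1\bx\cdots\bx\A_r$ consist of the sets that contain pairwise disjoint
members of $\A_1,\ldots,\A_r$. The inequality of van den Berg and
Kesten~\cite{BK} bounds the measure of this family from above. The next theorem
bounds it from below, once the biases are added.

\begin{theorem}\label{thm:unequal}
Let $p_1,\ldots,p_r>0$ satisfy $p_1+\cdots+p_r\leq1$. If
$\A_1,\ldots,\A_r\subseteq2^{[n]}$ are increasing and
$\mu_{p_i}(\A_i)\geq99/100$ for every $i\in[r]$, then
$$
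\mu_{p_1+\cdots+p_r}(\A_1\bx\cdots\bx\A_r)\geq\frac{74}{75}.
$$
In particular, the families are not cross-dependent.
\end{theorem}

\begin{remark}\label{rem:emc}
The Erd\H{o}s matching conjecture~\cite{Erdos} predicts the largest size of a
$k$-uniform family with no $r$ pairwise disjoint members. Its rainbow
version~\cite{AH,HLS} predicts the same bound for the smallest of $r$
cross-dependent families. For one family, the conjecture was proved by
Frankl~\cite{Frankl} for $n\geq(2r-1)k-r+1$, and by Frankl and
Kupavskii~\cite{FK} for $n\geq\frac53rk$ and large $r$. Recent work of Cao, Liu
and Zhang~\cite{CLZ} and of Chi, Sun and Wang~\cite{CSW} settles it for fixed
$k$ and large $r$. A full proof was announced in~\cite{Mishra}, but the later
papers~\cite{CLZ,CSW} regard the conjecture as open. The rainbow version is
known for $n\geq Crk$, with $C$ a large constant, by Keevash, Lifshitz, Long and
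Minzer~\cite{KLLM}; see also Kupavskii~\cite{Kupavskii}.

The bias $1/r$ corresponds to $k\to\infty$ and $n/(rk)\to1$ with $r$ fixed,
which lies outside all of these ranges. There the rainbow conjecture predicts
that the families~\eqref{eq:cover} are extremal. Theorem~\ref{thm:main}
determines the deficit up to a factor less than $2$ for large $r$, and at most
$5/2$ for every $r$. It does not prove the conjecture.
\end{remark}

\subsection{The quantile share problem}

Suppose that $n$ indivisible goods are to be divided among $r$ agents. Agent $i$
has a \emph{monotone valuation} $v_i:2^{[n]}\to\mathbb R$, meaning that
$v_i(A)\leq v_i(B)$ whenever $A\subseteq B$. An \emph{allocation} is an ordered
partition $(S_1,\ldots,S_r)$ of $[n]$, with empty parts allowed. A share
specifies the value that an agent may claim, in terms of her own valuation and
the number of agents. The best known example is the maximin share of
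Budish~\cite{Budish}, which cannot always be given to all agents at once, even
when the valuations are additive~\cite{KPW}.

Babichenko, Feldman, Holzman and Narayan~\cite{BFHN} proposed comparing an
agent's bundle with a random one. For $0<q<1$, let
$$
\tau_q(v,p)=\min\bigl\{t:\Pr_{X\sim\mu_p}[v(X)\leq t]\geq q\bigr\}.
$$
The \emph{$q$-quantile share} of agent $i$ is $\tau_q(v_i,1/r)$. It is
\emph{universally feasible} if, for all $n$, $r$ and all monotone valuations,
some allocation gives every agent at least this value. The central question
of~\cite{BFHN} is whether the $q$-quantile share is universally feasible for some
constant $q>0$.

They showed that $q=1/(2\e)$ works if the rainbow Erd\H{o}s matching conjecture
is true, and that no $q>1/\e$ works. They also obtained unconditional constants
for additive, unit-demand and matroid-rank valuations. Jain, Mizgerd and
Ravichandran~\cite{JMR} raised the conditional constant to $1/\e$. They proved
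unconditional feasibility for a thinned share, in which the random bundle has
bias $c/r$ for a small constant $c$. Thinning avoids the critical bias, and
\eqref{eq:linear} reaches only $q=1/r$ there. To our knowledge, no unconditional
constant was known for the original share. We answer the question affirmatively.

\begin{theorem}\label{thm:shares}
The $1/5$-quantile share is universally feasible. Moreover, given oracle access
to the values $v_i(A)$ and a number $0<\varepsilon<1$, a randomized algorithm
finds an allocation with
$$
v_i(S_i)\geq\tau_{1/5}(v_i,1/r)\qquad\text{for every }i\in[r]
$$
with probability at least $1-\varepsilon$, in time polynomial in $n$, $r$ and
$\log(1/\varepsilon)$.
\end{theorem}

Note that $1/5>1/(2\e)$. The definition extends to an agent who is entitled to a
fraction $p_i$ of the goods, by giving her random bundle the bias $p_i$. In this
setting we obtain a constant that depends neither on the number of agents nor on
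the ratios of their entitlements.

\begin{theorem}\label{thm:entitlements}
Let $p_1,\ldots,p_r>0$ have sum $1$, and let $v_1,\ldots,v_r$ be monotone
valuations. There is an allocation with $v_i(S_i)\geq\tau_{1/100}(v_i,p_i)$ for
every $i\in[r]$.
\end{theorem}

\subsection{Outline of the proof}

\paragraph{Proof strategy for Theorem~\ref{thm:main}.}
We join the two ingredients of~\cite{CLL}, the random partition and the
coordinate induction through a two-point inequality, into a single induction.
One step of the random partition gives an element to a uniformly random family,
and preserves each deficit in expectation. We choose the recipient instead: the
element goes to the family for which it lowers $\psi$ the most. We show that if
the sum in~\eqref{eq:main} is below $r$, then this choice does not increase it.
When no elements remain, every deficit is $0$ or $1$, and finiteness of the sum
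forces every deficit to be $0$.

For a concave $\psi$ the step would follow from Jensen's inequality. However,
$\psi$ must be large near $1$, since no family may be abandoned, and this forces
it to be convex somewhere. The two-point inequality
(Lemma~\ref{lem:two-point}) bounds the resulting loss for a family of deficit
$z$ by $c(\psi(z)-1)$, where $c\geq0$ is \emph{the same for all the families}.
The losses therefore have a nonpositive sum whenever the average of $\psi$ is at
most $1$.

The model for an inequality that is additive after a nonlinear change of scale
is the Ehrhard--Borell inequality for Gaussian measure~\cite{Ehrhard,Borell}.
Our sequential argument is close in spirit to van Handel's game-theoretic proof
of that inequality~\cite{vH}, and to the potential method of Erd\H{o}s and
Selfridge~\cite{ES}.

\paragraph{Proof strategy for Theorem~\ref{thm:unequal}.}
We apply the random partition to two families at a time, inside a random set of
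bias $p_i+p_j$. A second two-point inequality shows that the deficit of
$\A_i\bx\A_j$ is small when $p_i$ and $p_j$ are comparable. When they are not,
the deficit can grow slightly. Merging the two smallest biases first, as in
Huffman's algorithm~\cite{Huffman}, keeps these losses from accumulating.

\medskip\noindent\emph{Organization.}
Section~\ref{sec:pre} contains the preliminary facts.
Section~\ref{sec:critical} proves the two-point inequality,
Theorem~\ref{thm:main}, Corollary~\ref{cor:levels} and
Theorem~\ref{thm:unequal}. The results on quantile shares are deduced in
Section~\ref{sec:shares}. One elementary estimate is postponed to
Section~\ref{sec:analytic}, and Section~\ref{sec:concluding} states what remains
open.

\section{Preliminaries}\label{sec:pre}

All logarithms are natural. A family is \emph{increasing} if it is closed under
taking supersets. Passing to upward closures preserves cross-dependence and does
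not increase any deficit. Hence in Theorem~\ref{thm:main} and
Corollary~\ref{cor:levels}(i) we may assume that the families are increasing.

Fix an element $a$ of the ground set. The two \emph{restrictions} of $\A$ at $a$
are the families
$$
\A^0=\{A\in\A:a\notin A\},\qquad
\A^1=\{A\setminus\{a\}:a\in A\in\A\}
$$
on the remaining elements. If $\A$ is increasing, then so are its restrictions,
and
\begin{equation}\label{eq:restriction}
z_p(\A)=(1-p)z_p(\A^0)+pz_p(\A^1),
\qquad z_p(\A^1)\leq z_p(\A^0).
\end{equation}
\emph{Assigning $a$ to $j$} means replacing $\A_j$ by $\A_j^1$ and every other
$\A_i$ by $\A_i^0$. This operation preserves cross-dependence: given pairwise
disjoint representatives of the new families, add $a$ to the $j$-th one.

\subsection{Comparison between levels}

For $\F\subseteq\binom{[n]}k$ and $\ell\geq k$, let $\partial_{k\to\ell}\F$ be
the family of $\ell$-sets that contain a member of $\F$. The following result is
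needed only for Corollary~\ref{cor:levels}. It is contained in Theorems~1.2
and~1.6 and Lemma~2.6(iii) of~\cite{CLL}; for part~(i) see also~\cite{EKL}.

\begin{theorem}[Chang--Liu--Liu~\cite{CLL}]\label{thm:CLL}
For $0<p\leq q<1$, put $\beta(p,q)=\log(1-q)/\log(1-p)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $\A$ is increasing, then $z_q(\A)\leq z_p(\A)^{\beta(p,q)}$.
\item If $1\leq k\leq\ell<n$ and $\F\subseteq\binom{[n]}k$, then
$1-d(\partial_{k\to\ell}\F)\leq(1-d(\F))^{\beta(k/n,\ell/n)}$.
\end{enumerate}
\end{theorem}

Since $-\log(1-t)/t$ is increasing, we have $\beta(p,q)\geq q/p$.

\subsection{Auxiliary inequalities}

Write $\psi=U+V$, where
$$
U(z)=\frac53\sqrt z,\qquad V(z)=\frac z{1-z}.
$$
The next lemma measures how far $\psi$ is from satisfying Jensen's inequality.

\begin{lemma}\label{lem:gap}
Let $0<p\leq1/3$ and $0\leq z_1<z_0<1$. Put
$$
z=(1-p)z_0+pz_1,\quad \delta=z_0-z_1,\quad
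\Delta_U=U(z_0)-U(z_1),\quad \Delta_V=V(z_0)-V(z_1).
$$
Then
\begin{equation}\label{eq:gap}
(1-p)\psi(z_0)+p\psi(z_1)-\psi(z)\leq
p(1-p)\left(\frac{\delta\Delta_V}{1-z}-\frac{\Delta_U^2}{2U(z)}\right),
\end{equation}
and
\begin{equation}\label{eq:delta}
(1-p)\delta\leq z,\qquad \delta\leq\frac{2z\Delta_U}{U(z)}.
\end{equation}
If $z\leq1/2$, then also $\Delta_V\leq\delta/(1-z)^2$.
\end{lemma}

\begin{proof}
Put $y=1-z$, $y_0=1-z_0$ and $y_1=1-z_1$, so that
$\Delta_V=\delta/(y_0y_1)$. We have
$\bigl((1-p)y_1+py_0\bigr)y=y_0y_1+p(1-p)\delta^2$, and hence
$$
(1-p)V(z_0)+pV(z_1)-V(z)=\frac{1-p}{y_0}+\frac p{y_1}-\frac1y
=p(1-p)\frac{\delta\Delta_V}{y}.
$$
Let $\overline U=(1-p)U(z_0)+pU(z_1)$. Since $U^2$ is linear,
$U(z)^2=\overline U^2+p(1-p)\Delta_U^2$. Thus $\overline U\leq U(z)$ and
$$
U(z)-\overline U=\frac{p(1-p)\Delta_U^2}{U(z)+\overline U}
\geq\frac{p(1-p)\Delta_U^2}{2U(z)}.
$$
These two relations give~\eqref{eq:gap}.

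The first bound in~\eqref{eq:delta} follows from $z=z_1+(1-p)\delta$. For the
second, $z\geq(z_0+z_1)/2$ gives $\sqrt{z_0}+\sqrt{z_1}\leq2\sqrt z$, and so
$$
\delta=\tfrac35\Delta_U\bigl(\sqrt{z_0}+\sqrt{z_1}\bigr)
\leq\tfrac65\Delta_U\sqrt z=\frac{2z\Delta_U}{U(z)}.
$$
Finally, $y_0=y-p\delta$ and $y_1=y+(1-p)\delta$. If $z\leq1/2$, then
$$
y_0y_1-y^2=\delta\bigl((1-2p)y-p(1-p)\delta\bigr)
\geq\delta\bigl((1-2p)y-pz\bigr)\geq\frac{\delta(y-z)}3\geq0.
$$
This proves the last assertion.
\end{proof}

\section{Critical-sum inequalities}\label{sec:critical}

\subsection{The two-point inequality}

The essential feature of the next lemma is that $c$ depends on $p$ and $w$
alone.

\begin{lemma}[Two-point inequality]\label{lem:two-point}
Let $0<p\leq1/3$ and $w\geq0$, and put
$$
\kappa=\frac{1-p}2,\qquad c=p\min\{\kappa w^2,w\}.
$$
If $0\leq z_1\leq z_0<1$ and $\psi(z_0)-\psi(z_1)\leq w$, then
\begin{equation}\label{eq:two-point}
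\psi(z_0)-pw-1\leq(1+c)\Bigl(\psi\bigl((1-p)z_0+pz_1\bigr)-1\Bigr).
\end{equation}
\end{lemma}

Its proof uses the following estimate, which is established in
Section~\ref{sec:analytic}.

\begin{proposition}\label{prop:analytic}
Let $0<z<1$ and $t>0$, and put $u=U(z)$ and $v=V(z)$. Suppose that $z\geq3/10$
or that $t\leq 2z/\bigl(u(1-z)^2\bigr)$. Then
$$
\frac{4vt-1}{(1+t)^2}\leq u(u+v-1).
$$
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:two-point}]
Put $z=(1-p)z_0+pz_1$, $u=U(z)$, $v=V(z)$ and $b=\psi(z)=u+v$. Let
$$
\Delta=\psi(z_0)-\psi(z_1),\qquad
J=(1-p)\psi(z_0)+p\psi(z_1)-b=\psi(z_0)-p\Delta-b.
$$
Then \eqref{eq:two-point} is equivalent to
\begin{equation}\label{eq:goal}
J\leq p(w-\Delta)+c(b-1).
\end{equation}
We first prove three estimates:
\begin{align}
J&\leq p\kappa\Delta^2(b-1)&&\text{for all }z,\label{eq:small-step}\\
J&\leq p\Delta(b-1)&&\text{if }z\geq9/25,\label{eq:large-step}\\
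\kappa\Delta&\leq\min\{1,b\}&&\text{if }z\leq9/25.\label{eq:step-size}
\end{align}
They are trivial when $z_0=z_1$. Otherwise we use the notation of
Lemma~\ref{lem:gap}.

Let $t=\Delta_V/\Delta_U$, so that $\Delta=(1+t)\Delta_U$. By~\eqref{eq:gap} and
the second bound in~\eqref{eq:delta},
$$
J\leq p(1-p)\left(\frac{2v\Delta_U\Delta_V}{u}-\frac{\Delta_U^2}{2u}\right)
=p\kappa\Delta^2\cdot\frac{4vt-1}{u(1+t)^2}.
$$
If $z\leq3/10$, then Lemma~\ref{lem:gap} gives
$$
t\leq\frac{\delta}{(1-z)^2\Delta_U}\leq\frac{2z}{u(1-z)^2}.
$$
Hence Proposition~\ref{prop:analytic} applies for every $z$, and
\eqref{eq:small-step} follows.

If $z\geq9/25$, then $u\geq1$ and so $v\leq b-1$. Dropping the negative term
in~\eqref{eq:gap} and using $(1-p)\delta\leq z$, we get
$J\leq pv\Delta_V\leq p\Delta(b-1)$. This is~\eqref{eq:large-step}.

Suppose that $z\leq9/25$. Since $(1-p)z_0\leq z$, we have $z_0\leq3z/2$, and
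$$
(1-p)U(z_0)\leq u,\qquad
(1-p)V(z_0)\leq\frac{z}{1-3z/2}\leq\frac32v,
$$
where the last step uses $z\leq2/5$. Therefore
$\kappa\Delta\leq\kappa\psi(z_0)\leq\frac12u+\frac34v$. This is at most $b$, and
also at most $\frac12+\frac34\cdot\frac9{16}<1$. This
proves~\eqref{eq:step-size}.

\medskip
\noindent\textbf{Case 1: $b\geq1$.}
We have $J\leq p\min\{\kappa\Delta^2,\Delta\}(b-1)$. For $z\geq9/25$ this follows
from \eqref{eq:small-step} and~\eqref{eq:large-step}, and for $z\leq9/25$ from
\eqref{eq:small-step} and~\eqref{eq:step-size}. Since $\Delta\leq w$, we obtain
$J\leq c(b-1)$, which implies~\eqref{eq:goal}.

\medskip
\noindent\textbf{Case 2: $b<1$.}
Here $z<9/25$, so $\kappa\Delta\leq b<1$. If $w\leq1/\kappa$, then
$$
\kappa w^2-\kappa\Delta^2=(\kappa w+\kappa\Delta)(w-\Delta)\leq(1+b)(w-\Delta).
$$
If $w\geq1/\kappa$, then
$$
w-\kappa\Delta^2=\Bigl(w-\frac1\kappa\Bigr)
+(1+\kappa\Delta)\Bigl(\frac1\kappa-\Delta\Bigr)\leq(1+b)(w-\Delta).
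$$
In both cases $c-p\kappa\Delta^2\leq p(1+b)(w-\Delta)$.
By~\eqref{eq:small-step},
$$
J-c(b-1)\leq(c-p\kappa\Delta^2)(1-b)\leq p(1-b^2)(w-\Delta)\leq p(w-\Delta).
$$
This is~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:levels}}

Call $\Phi=\sum_{i=1}^r\psi(z_{1/r}(\A_i))$ the \emph{potential} of the tuple
$(\A_1,\ldots,\A_r)$.

\begin{proposition}\label{prop:step}
Let $r\geq3$, and let $\A_1,\ldots,\A_r$ be increasing families with potential
$\Phi<r$. For every element $a$ of the ground set, there is $j\in[r]$ such that
assigning $a$ to $j$ produces a tuple of potential at most $\Phi$.
\end{proposition}

\begin{proof}
Put $p=1/r$, $z_i=z_p(\A_i)$, $z_{i,0}=z_p(\A_i^0)$ and $z_{i,1}=z_p(\A_i^1)$.
Since
$$
\psi(1-p)=\tfrac53\sqrt{1-p}+r-1>r,
$$
every $z_i$ is less than $1-p$. By~\eqref{eq:restriction}, it follows that
$z_{i,1}\leq z_{i,0}<1$.

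Choose $j$ to maximize $\psi(z_{j,0})-\psi(z_{j,1})$, and let $w$ be the maximum.
After $a$ is assigned to $j$, the potential is $\Phi'=\sum_i\psi(z_{i,0})-w$.
Apply Lemma~\ref{lem:two-point} with this $w$ to each of the $r$ families, and
add the results. As $rp=1$, we get
$$
\Phi'-r=\sum_{i=1}^r\bigl(\psi(z_{i,0})-pw-1\bigr)
\leq(1+c)(\Phi-r)\leq\Phi-r.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $r=2$, then by~\eqref{eq:linear} some deficit is at least $1/2$, and
$\psi(1/2)>2$. Let $r\geq3$, and suppose that increasing cross-dependent families
have potential less than $r$. Assign the elements one at a time according to
Proposition~\ref{prop:step}. We arrive at cross-dependent families on the empty
ground set with finite potential. Each of them is $\varnothing$ or
$\{\varnothing\}$, and the first option has deficit $1$ and infinite potential.
Thus every family equals $\{\varnothing\}$, which contradicts cross-dependence.
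\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:levels}]
For (i), suppose that $z_p(\A_i)\leq5^{-rp}$ for every $i$. Since
$\beta(p,1/r)\geq1/(rp)$, Theorem~\ref{thm:CLL}(i) gives
$z_{1/r}(\A_i)\leq1/5$ for every $i$. This contradicts Theorem~\ref{thm:main}.

For (ii), let $k$ be large and put $\ell=\lfloor\gamma k-k^{2/3}\rfloor$, so that
$k\leq\ell<n$. A set $X\sim\mu_{1/r}$ has expected size $m=n/r\geq\gamma k$, and
the variance of its size is at most $m$. The function $m/(m-\ell)^2$ decreases
for $m>\ell$, so Chebyshev's inequality gives
$$
\Pr[|X|<\ell]\leq\frac{m}{(m-\ell)^2}\leq\gamma k^{-1/3}.
$$
Let $\A_i$ be the upward closure of $\F_i$. By Theorem~\ref{thm:CLL}(ii), on each
level from $\ell$ to $n-1$ the proportion of sets outside $\A_i$ is at most
$(1-d(\F_i))^{\ell/k}$. The same bound holds trivially on level $n$. Choose $i$
with $z_{1/r}(\A_i)>1/5$. Then
$$
\tfrac15<\gamma k^{-1/3}+(1-d(\F_i))^{\ell/k},
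$$
and the claim follows because $\ell/k\to\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unequal}}

For $0<\alpha<1$ and $f:2^{[n]}\to\mathbb R$, let $T_\alpha f(X)$ be the expected
value of $f$ on the random subset of $X$ that retains each element independently
with probability $\alpha$. The next lemma is a hypercontractive inequality for
decreasing functions, with an exponent that does not depend on the bias. It is a
Bernoulli analogue of the restricted hypercontractivity of Nourdin, Peccati and
Yang~\cite{NPY} on Poisson space. The tensorization argument is the classical one
of Bonami~\cite{Bonami}.

\begin{lemma}\label{lem:hyper}
Let $0<\alpha<1$ and $0<s\leq1$, and let $f:2^{[n]}\to[0,\infty)$ be decreasing.
Then
$$
\|T_\alpha f\|_{L^2(\mu_s)}\leq\|f\|_{L^{1+\alpha}(\mu_{\alpha s})}.
$$
\end{lemma}

\begin{proof}
Put $\lambda=1+\alpha$ and $p=\alpha s$. For $n=1$ we may normalize so that
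$f(\varnothing)=1$ and $f(\{1\})=1-t$, with $0\leq t\leq1$. The bound
$1-\alpha x\geq(1-x)^\alpha$ gives
$$
1-(1-\alpha t)^2=2\alpha\int_0^t(1-\alpha x)\,dx
\geq2\alpha\int_0^t(1-x)^\alpha\,dx
=\frac{2\alpha}\lambda\bigl(1-(1-t)^\lambda\bigr).
$$
As $2/\lambda\geq1$, Bernoulli's inequality now yields
$$
\|T_\alpha f\|_2^2\leq1-\frac{2p}\lambda\bigl(1-(1-t)^\lambda\bigr)
\leq\Bigl(1-p\bigl(1-(1-t)^\lambda\bigr)\Bigr)^{2/\lambda}=\|f\|_\lambda^2.
$$

For $n>1$, define $f_0(X)=f(X)$ and $f_1(X)=f(X\cup\{n\})$ for
$X\subseteq[n-1]$. Put $g_0=T_\alpha f_0$ and $g_1=T_\alpha f_1$, so that
$g_0\geq g_1\geq0$. Apply the case $n=1$ to the pair $(g_0(X),g_1(X))$ for each
$X$, then the triangle inequality in $L^{2/\lambda}(\mu_s)$, and then the
induction hypothesis. This gives
\begin{align*}
\|T_\alpha f\|_2^\lambda
&\leq\bigl\|(1-p)g_0^\lambda+pg_1^\lambda\bigr\|_{2/\lambda}
\leq(1-p)\|g_0\|_2^\lambda+p\|g_1\|_2^\lambda\\
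&\leq(1-p)\|f_0\|_\lambda^\lambda+p\|f_1\|_\lambda^\lambda
=\|f\|_\lambda^\lambda.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:merge}
Let $\A,\B$ be increasing, let $p,q>0$ with $p+q\leq1$, and put
$\lambda=1+p/(p+q)$. Then
$$
z_{p+q}(\A\bx\B)^{1/2}\leq z_p(\A)^{1/\lambda}+z_q(\B)^{1/(3-\lambda)}.
$$
\end{lemma}

\begin{proof}
Put $\alpha=p/(p+q)$, and let $f$ and $g$ be the indicator functions of
$2^{[n]}\setminus\A$ and $2^{[n]}\setminus\B$. Both are decreasing. If
$X\notin\A\bx\B$, then $f(A)+g(X\setminus A)\geq1$ for every $A\subseteq X$.
Average this over the random set $A$ that retains each element of $X$ with
probability $\alpha$. We obtain $T_\alpha f(X)+T_{1-\alpha}g(X)\geq1$. Hence
$$
z_{p+q}(\A\bx\B)^{1/2}\leq
\|T_\alpha f\|_{L^2(\mu_{p+q})}+\|T_{1-\alpha}g\|_{L^2(\mu_{p+q})},
$$
and Lemma~\ref{lem:hyper} bounds the two terms as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unequal}]
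Put $\eta=1/75$. Start from the list of \emph{original} entries $(\A_i,p_i)$.
While the list has more than one entry, take two entries $(\A,p)$ and $(\B,q)$
with the smallest biases, where $p\geq q$, and replace them by the \emph{merged}
entry $(\A\bx\B,p+q)$. The operation $\bx$ is associative and commutative on
increasing families. It is therefore enough to show that every merged entry has
deficit at most $\eta$ at its own bias.

Immediately after a merge, every bias in the list is at least $p$, and the new
bias is at most $2p$. The smallest bias never decreases. So at all times the bias
of a merged entry is at most twice the smallest bias in the list. In particular,
\emph{if $p>2q$, then $(\A,p)$ is an original entry}.

Let $\lambda=1+p/(p+q)$. For $0<a\leq\eta$, the function
$$
h_a(x)=a^{1/x}+\eta^{1/(3-x)}
$$
is convex on $[1,2]$, because $\e^{-L/x}$ is convex for $0<x\leq L/2$ and
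$\log75>4$. Since $0.65^{10}>\eta$ and $0.35^4>\eta$, we have
\begin{equation}\label{eq:endpoint}
h_\eta(4/3)=h_\eta(5/3)=\eta^{1/2}\bigl(\eta^{1/10}+\eta^{1/4}\bigr)<\eta^{1/2}.
\end{equation}
By induction, both entries being merged have deficit at most $\eta$.

\medskip
\noindent\textbf{Case 1: $p\leq2q$.}
Here $3/2\leq\lambda\leq5/3$. Lemma~\ref{lem:merge}, convexity and
\eqref{eq:endpoint} give $z_{p+q}(\A\bx\B)^{1/2}\leq h_\eta(\lambda)<\eta^{1/2}$.

\medskip
\noindent\textbf{Case 2: $p>2q$.}
Now $5/3<\lambda<2$ and $z_p(\A)\leq1/100$. We have
$h_{1/100}(5/3)<\eta^{1/2}$ by~\eqref{eq:endpoint}, and
$$
h_{1/100}(2)=\frac1{10}+\frac1{75}=\frac{17}{150}<\eta^{1/2}.
$$
Lemma~\ref{lem:merge} and convexity again give
$z_{p+q}(\A\bx\B)^{1/2}\leq h_{1/100}(\lambda)<\eta^{1/2}$.
\end{proof}

\section{Proofs of the quantile share theorems}\label{sec:shares}

\subsection{Existence}

\begin{proof}[Proof of feasibility in Theorems~\ref{thm:shares}
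and~\ref{thm:entitlements}]
We may assume that $r\geq2$. Take $q=1/5$ and $p_i=1/r$ for the first theorem,
and $q=1/100$ for the second. The family
$$
\A_i=\{A\subseteq[n]:v_i(A)\geq\tau_q(v_i,p_i)\}
$$
is increasing. By the minimality in the definition of $\tau_q$, its deficit at
bias $p_i$ is less than $q$. Theorem~\ref{thm:main} or
Theorem~\ref{thm:unequal}, respectively, provides pairwise disjoint sets
$A_i\in\A_i$. Give $A_i$ to agent $i$ and distribute the remaining goods
arbitrarily. By monotonicity, every agent receives at least her share.
\end{proof}

\subsection{The algorithm}

The algorithm follows the proof of Theorem~\ref{thm:main}, with deficits
estimated by sampling. The gap between $\psi(1/5)$ and $1$ absorbs the errors.

\begin{proof}[Proof of the algorithmic part of Theorem~\ref{thm:shares}]
Sample $O(\log(2r/\varepsilon))$ bundles from $\mu_{1/r}$. By the
Dvoretzky--Kiefer--Wolfowitz inequality~\cite{DKW}, with probability at least
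$1-\varepsilon/2$ the empirical distribution function of every $v_i(X)$ is
uniformly within $0.0005$ of the true one. Assume that this happens. Let $t_i$ be
the least value at which the empirical distribution function of $v_i(X)$ reaches
$0.2005$, and put $\A_i=\{A:v_i(A)\geq t_i\}$. Then
$$
t_i\geq\tau_{1/5}(v_i,1/r),\qquad z_{1/r}(\A_i)\leq0.201.
$$
It remains to find an allocation with $S_i\in\A_i$ for all $i$. If $r=2$, a
uniformly random allocation succeeds with probability greater than $1/2$, so
$O(\log(2/\varepsilon))$ trials suffice.

Let $r\geq3$. Since $\psi(0.201)<0.999$, the initial potential is at most
$0.999r$. Let $\widetilde\psi=\min\{\psi,r\}$, and define the \emph{truncated
potential} by using $\widetilde\psi$ in place of $\psi$. If the truncated
potential is less than $r$, then it equals the potential. Since $V'=(1+V)^2$, the
function $\min\{V,r\}$ is $(r+1)^2$-Lipschitz. Consequently, for
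$\theta=(10^5rn)^{-2}$ and $|z-z'|\leq\theta$,
$$
\bigl|\widetilde\psi(z)-\widetilde\psi(z')\bigr|
\leq(r+1)^2\theta+\tfrac53\sqrt\theta\leq\frac1{4000n}.
$$

Process the goods in any order. When a good is considered, estimate the deficits
of the $2r$ restrictions of the current families at that good to within $\theta$.
Each is the probability that $v_i(S\cup X)<t_i$, where $S$ is a known set and $X$
is a $(1/r)$-biased subset of the later goods. By Hoeffding's inequality,
$O(\theta^{-2}\log(rn/\varepsilon))$ queries per estimate make all $2rn$
estimates accurate with probability at least $1-\varepsilon/2$. Assign the good
to an agent for whom the estimated truncated potential after the assignment is
smallest.

Each estimated truncated potential has error at most $r/(4000n)$. Suppose that
the current potential is $\Phi<r$. By Proposition~\ref{prop:step}, the new
truncated potential is at most $\Phi+r/(2000n)$. By induction, the potential
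after $j\leq n$ goods is at most
$$
0.999r+\frac{jr}{2000n}<r.
$$
At the end every deficit is $0$ or $1$ and the potential is finite. Hence every
deficit is $0$, that is, $S_i\in\A_i$ for every $i$.
\end{proof}

\section{The analytic inequality}\label{sec:analytic}

This section proves Proposition~\ref{prop:analytic}. After the variable $t$ is
eliminated, what remains is the following inequality in one variable.

\begin{lemma}\label{lem:polynomial}
For $0\leq x\leq\sqrt{3/10}$, put $y=1-x^2$ and
$$
P(x)=24x^3y-5y^4,\qquad Q(x)=5y^2+6x,\qquad
R(x)=\frac53x^2+\frac{x^3}{y}-x.
$$
Then $3P(x)/Q(x)^2\leq R(x)$.
\end{lemma}

\begin{proof}
We have
$$
P'(x)=24x^2(3-5x^2)+40xy^3,\qquad
P''(x)=48x(3-10x^2)+40y^2(1-7x^2),
$$
so $P$ is increasing on the given interval. The function $R$ is convex, since its
power series has nonnegative coefficients beyond the linear term. Direct
evaluation gives
\begin{gather*}
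P(0.3)<-2.8,\qquad P(0.45)<-0.27,\qquad
R(0.45)>0,\qquad 0<R'(0.45)<1.4,\\
R(1/2)=\tfrac1{12},\qquad R'(1/2)=\tfrac{17}9.
\end{gather*}
For $x\leq0.45$ we have
$$
6-Q(x)=(1-3x)^2+x^2(1-5x^2)\geq0.
$$
Indeed, both terms are nonnegative if $x^2\leq1/5$, and otherwise the first
exceeds $0.1$ while the second exceeds $-0.003$. As $P$ is negative in this
range, it follows that
\begin{equation}\label{eq:Q}
\frac{3P(x)}{Q(x)^2}\leq\frac{P(x)}{12}\qquad(0\leq x\leq0.45).
\end{equation}

\medskip
\noindent\textbf{Case 1: $0\leq x\leq0.3$.}
Here $P(x)/12<-0.23$, whereas $R(x)\geq\frac53x^2-x\geq-0.15$. The claim follows
from~\eqref{eq:Q}.

\medskip
\noindent\textbf{Case 2: $0.3\leq x\leq0.45$.}
The first term of $P''(x)$ is at least $48\cdot0.3\cdot0.975>14$, and the second
is at least $-40\cdot0.91^2\cdot0.4175>-14$. Thus $P$ is convex here and lies
below its chord, so
$$
\frac{P(x)}{12}\leq-\frac{2.8}{12}\cdot\frac{0.45-x}{0.15}
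=-\frac{14}9(0.45-x).
$$
The tangent to $R$ at $0.45$ gives $R(x)\geq-1.4(0.45-x)$. Now
apply~\eqref{eq:Q}.

\medskip
\noindent\textbf{Case 3: $0.45\leq x\leq\sqrt{3/10}$.}
The same tangent shows that $R(x)>0$, so we may assume that $P(x)>0$. The first
term of $P'$ is at most $10.8$. The second decreases on this interval and is less
than $9.2$ at $0.45$. Hence $P'<20$, and
$$
0<P(x)\leq-0.27+20(x-0.45)\leq20(x-0.46).
$$
Also $Q'(x)=6-20xy<0$, because $xy\geq0.45\cdot0.7>0.3$. Thus
$Q(x)\geq Q(\sqrt{3/10})>5.7$ and $Q(x)^2>32.4$. Using the tangent to $R$ at
$1/2$, we conclude that
$$
\frac{3P(x)}{Q(x)^2}\leq\frac{50}{27}(x-0.46)
\leq\frac{17}9\Bigl(x-\frac{31}{68}\Bigr)
=\frac1{12}+\frac{17}9\Bigl(x-\frac12\Bigr)\leq R(x).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:analytic}]
Let $h(t)=(4vt-1)/(1+t)^2$. Its derivative has the sign of $4v+2-4vt$. Hence $h$
increases up to $t_*=1+1/(2v)$ and decreases afterwards, and its maximum is
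$$
h(t_*)=\frac{4v^2}{4v+1}.
$$

\medskip
\noindent\textbf{Case 1: $z\geq9/25$.}
Then $u\geq1$, and $h(t)\leq v\leq u(u+v-1)$.

\medskip
\noindent\textbf{Case 2: $3/10\leq z\leq9/25$.}
Then $3/7\leq v\leq9/16$ and $u\geq0.91$. Thus $h(t)\leq\frac9{13}v<0.7v$, while
$$
u(u+v-1)\geq0.91(v-0.09)\geq0.91\cdot0.79\,v>0.7v.
$$

\medskip
\noindent\textbf{Case 3: $z<3/10$.}
Put $x=\sqrt z$ and $y=1-z$, so that $u=5x/3$ and $v=x^2/y$. The hypothesis says
that $t\leq t_0$, where $t_0=6x/(5y^2)$. Since $t_0<2<t_*$, we have
$h(t)\leq h(t_0)$. In the notation of Lemma~\ref{lem:polynomial},
$$
h(t_0)=\frac{5P(x)}{Q(x)^2},\qquad u(u+v-1)=\frac53R(x),
$$
and that lemma completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\paragraph{The best constant.}
Let $q^*$ be the supremum of the numbers $q$ for which the $q$-quantile share is
universally feasible. Theorem~\ref{thm:shares} and the example~\eqref{eq:cover}
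give
$$
\frac15\leq q^*\leq\frac1\e.
$$
We have not determined $q^*$. The rainbow Erd\H{o}s matching conjecture would
imply that $q^*=1/\e$~\cite{JMR}. More precisely, it predicts that
cross-dependent families always satisfy
$\max_iz_{1/r}(\A_i)\geq(1-1/r)^{r-1}$. The function~\eqref{eq:psi} was chosen
because its two terms have explicit Jensen gaps, and we make no claim that it is
optimal.

\paragraph{Unequal entitlements.}
Two questions remain in this setting. The first is whether unequal entitlements
lower the best constant at all. The second is whether the allocation in
Theorem~\ref{thm:entitlements} can be found in polynomial time. Our proof passes
through the families $\A\bx\B$, and it gives no efficient way to test membership
in them.

\begin{thebibliography}{99}

\bibitem{AH}
R.~Aharoni and D.~Howard.
A rainbow $r$-partite version of the Erd\H{o}s--Ko--Rado theorem.
\emph{Combin. Probab. Comput.}, 26:321--337, 2017.

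\bibitem{BFHN}
Y.~Babichenko, M.~Feldman, R.~Holzman, and V.~V. Narayan.
Fair division via quantile shares.
In \emph{Proc. 56th ACM Symposium on Theory of Computing (STOC)}, 2024.

\bibitem{BK}
J.~van~den Berg and H.~Kesten.
Inequalities with applications to percolation and reliability.
\emph{J. Appl. Probab.}, 22:556--569, 1985.

\bibitem{Bonami}
A.~Bonami.
\'Etude des coefficients de Fourier des fonctions de $L^p(G)$.
\emph{Ann. Inst. Fourier}, 20:335--402, 1970.

\bibitem{Borell}
C.~Borell.
The Ehrhard inequality.
\emph{C. R. Math. Acad. Sci. Paris}, 337:663--666, 2003.

\bibitem{Budish}
E.~Budish.
The combinatorial assignment problem: approximate competitive equilibrium from
equal incomes.
\emph{J. Polit. Econ.}, 119:1061--1103, 2011.

\bibitem{CLZ}
M.~Cao, H.~Liu, and H.~Zhang.
A near-optimal linear range for the Erd\H{o}s matching conjecture.
arXiv:2608.19118, 2026.

\bibitem{CLL}
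F.~Chang, H.~Liu, and M.~Liu.
Upper-shadow comparisons on the slice and the Frankl--Tokushige product
conjectures.
arXiv:2607.21589, 2026.

\bibitem{CSW}
C.~Chi, S.~Sun, and Y.~Wang.
A proof of the Erd\H{o}s matching conjecture for large matchings via sharp tail
probability for sums of i.i.d. nonnegative random variables.
arXiv:2610.16203, 2026.

\bibitem{DKW}
A.~Dvoretzky, J.~Kiefer, and J.~Wolfowitz.
Asymptotic minimax character of the sample distribution function and of the
classical multinomial estimator.
\emph{Ann. Math. Statist.}, 27:642--669, 1956.

\bibitem{Ehrhard}
A.~Ehrhard.
Sym\'etrisation dans l'espace de Gauss.
\emph{Math. Scand.}, 53:281--301, 1983.

\bibitem{EKL}
D.~Ellis, N.~Keller, and N.~Lifshitz.
Stability versions of Erd\H{o}s--Ko--Rado type theorems via isoperimetry.
\emph{J. Eur. Math. Soc.}, 21:3857--3902, 2019.

\bibitem{Erdos}
P.~Erd\H{o}s.
A problem on independent $r$-tuples.
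\emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.}, 8:93--95, 1965.

\bibitem{ES}
P.~Erd\H{o}s and J.~L. Selfridge.
On a combinatorial game.
\emph{J. Combin. Theory Ser. A}, 14:298--301, 1973.

\bibitem{Frankl}
P.~Frankl.
Improved bounds for Erd\H{o}s' matching conjecture.
\emph{J. Combin. Theory Ser. A}, 120:1068--1072, 2013.

\bibitem{FK}
P.~Frankl and A.~Kupavskii.
The Erd\H{o}s matching conjecture and concentration inequalities.
\emph{J. Combin. Theory Ser. B}, 157:366--400, 2022.

\bibitem{vH}
R.~van Handel.
The Borell--Ehrhard game.
\emph{Probab. Theory Related Fields}, 170:555--585, 2018.

\bibitem{HLS}
H.~Huang, P.-S. Loh, and B.~Sudakov.
The size of a hypergraph and its matching number.
\emph{Combin. Probab. Comput.}, 21:442--450, 2012.

\bibitem{Huffman}
D.~A. Huffman.
A method for the construction of minimum-redundancy codes.
\emph{Proc. IRE}, 40:1098--1101, 1952.

\bibitem{JMR}
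V.~Jain, C.~Mizgerd, and S.~Ravichandran.
Thinned quantile shares are universally feasible.
Preprint, 2026.

\bibitem{KLLM}
P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer.
Global hypercontractivity and its applications.
arXiv:2103.04604, 2021.

\bibitem{Kupavskii}
A.~Kupavskii.
Rainbow version of the Erd\H{o}s matching conjecture via concentration.
\emph{Comb. Theory}, 3(1), 2023.

\bibitem{KPW}
D.~Kurokawa, A.~D. Procaccia, and J.~Wang.
Fair enough: guaranteeing approximate maximin shares.
\emph{J. ACM}, 65(2), Article 8, 2018.

\bibitem{Mishra}
T.~K. Mishra.
Erd\H{o}s matching (conjecture) theorem.
arXiv:2602.01471, 2026.

\bibitem{NPY}
I.~Nourdin, G.~Peccati, and X.~Yang.
Restricted hypercontractivity on the Poisson space.
\emph{Proc. Amer. Math. Soc.}, 148:3617--3632, 2020.

\end{thebibliography}

\end{document}
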